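\documentclass{llncs}
\usepackage{amsmath,amssymb}
\newcommand{\Wh}{\mathrm{Wh}}
\newcommand{\type}{\mathrm{type}}
\begin{document}

\mainmatter

\title{Obtaining a Planar Graph by Vertex Deletion\\ in Single-Exponential Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle

\begin{abstract}
The $k$-\textsc{Apex} problem asks for at most $k$ vertices of an $n$-vertex graph whose removal leaves a planar graph. Marx and Schlotter solved it in time $f(k)n^2$. Jansen, Lokshtanov and Saurabh improved this to $2^{O(k\log k)}n$ and asked whether time $2^{O(k)}n^{O(1)}$ is possible. We give a deterministic algorithm with running time $2^{O(k)}n$. The main step shows that deleting at most $k$ vertices on one side of a separation of order $t$ can produce only $2^{O(k+t)}$ different behaviours with respect to planarity.

\noindent {\bf Keywords:} Planar graph, Apex graph, Vertex planarization, Single-exponential FPT algorithm.
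\end{abstract}

\section{Introduction}

Many algorithms for planar graphs extend to graphs that become planar after a few vertices are removed, provided that these vertices are known. Finding a smallest such set is NP-hard \cite{lew80}. It is therefore natural to take the number $k$ of removed vertices as a parameter. The resulting problem is called $k$-\textsc{Apex}, or \textsc{Vertex Planarization}.

The theory of graph minors gives a cubic algorithm for each fixed $k$ \cite{sey95,sey04}. Marx and Schlotter \cite{mar12} found a direct algorithm with running time $f(k)n^2$, which first reduces the treewidth and then solves the reduced instance. Kawarabayashi \cite{kaw09} made the dependence on $n$ linear. The best earlier bound known to us is $2^{O(k\log k)}n$, due to Jansen, Lokshtanov and Saurabh \cite{jan14}, who asked for an algorithm with running time $2^{O(k)}n^{O(1)}$. Such algorithms exist for deletion to minor-closed classes that exclude a planar graph \cite{fom12,kim16}. For bounded genus \cite{koc19} and for general minor-closed classes \cite{mor24}, there are algorithms whose exponent is a polynomial in $k$.

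The factor $\log k$ in \cite{jan14} comes from a dynamic program that takes time $2^{O(w\log w)}n$ on graphs of treewidth $w$ and is run with $w=O(k)$. Pilipczuk \cite{pil17} showed that this dependence on $w$ is optimal under the Exponential Time Hypothesis (ETH). This suggested that a faster algorithm would have to avoid dynamic programming on graphs of treewidth $\Theta(k)$.

In this paper we solve $k$-\textsc{Apex} in time $2^{O(k)}n$, which answers the question of \cite{jan14} and keeps the linear dependence on $n$. We still use dynamic programming, but we show that only $2^{O(k+w)}$ states can be reached with $k$ deletions. There are only single-exponentially many unlabelled planar maps of a given size, so the difficulty is to say where the labelled vertices of a bag lie. If the input graph is planar, one fixed spanning tree locates them for all solutions at once. We reduce the general case to this one by proving that a graph with four disjoint solutions can be cut into planar parts of total boundary $O(k)$.

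Our treewidth reduction follows the plan of \cite{jan14}: recursion on a contracted matching, as in \cite{bod96}, and layering, as in \cite{bak94,kle08}. We prove it in the form that we need, but the new contribution is the bounded treewidth phase. There, too, we use earlier ideas: partial embeddings as states \cite{jan14}, the counting of non-crossing structures \cite{dor10}, and the marking of bags in protrusion decompositions \cite{fom12,kim16}.

Under ETH, time $2^{o(k)}n^{O(1)}$ is impossible, by a reduction from \textsc{Vertex Cover} (see \cite{koc19}). However, recent preprints report subexponential algorithms for \textsc{Vertex Cover} and other deletion problems (see \cite{kun26,tsu26}), which contradicts that hypothesis. We therefore do not claim that our bound is optimal. Our proofs use no complexity assumption.

Section~\ref{notation} fixes the notation and Sect.~\ref{overview} outlines the algorithm. Sections~\ref{phaseI} and~\ref{phaseII} describe its two phases. Section~\ref{counting} bounds the number of states.

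\section{Notation}
\label{notation}

Input graphs are simple. We allow parallel edges when forming unions, as they do not affect planarity. An \emph{apex set} of $G$ is a set $X\subseteq V(G)$ such that $G-X$ is planar. A vertex set is \emph{connected} if it induces a connected graph. We write $G/R$ for the simple graph obtained by contracting a connected set or a matching $R$. Cyclic orders are considered up to reversal.

Let $M\subseteq V(G)$. An \emph{$M$-bridge} is either an edge with both ends in $M$, or a component of $G-M$ (its \emph{interior}) together with the edges joining it to $M$. The vertices of a bridge that lie in $M$ are its \emph{attachments}. For a subgraph $K$, the \emph{$K$-bridges} are the $V(K)$-bridges other than the edges of $K$. Euler's formula gives the following.

\begin{description}
\item[(E)] In a planar graph, at most $2|M|$ of the $M$-bridges have three or more attachments, and these have at most $6|M|$ attachments in total. At most $3|M|$ pairs occur as attachment sets.
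\end{description}

Let a planar graph be drawn with its components side by side. The vertices on the outer face have \emph{level} $1$. Those on the outer face after levels $1,\dots,i$ have been removed have level $i+1$. An embedding and its levels can be computed in linear time \cite{hop74,bak94}. The following facts are standard.

\begin{description}
\item[(L1)] The levels of two vertices on a common face differ by at most one.
\item[(L2)] Let $Q$ be a component of the graph induced by the levels greater than $i\ge1$. Its vertices of level $i+1$ form a connected set. It is enclosed by a cycle of level $i$ that encloses only vertices of greater level. This cycle contains all neighbours of $Q$.
\item[(L3)] Any $p$ consecutive levels induce a graph of treewidth at most $3p$.
\end{description}

In a tree decomposition of a graph $P$, the bag of a node $\tau$ is denoted by $\beta_\tau$. The \emph{adhesion set} of a tree edge is the intersection of its two bags. The \emph{torso} $K_\tau$ is obtained from $P[\beta_\tau]$ by joining any two vertices that are adjacent to a common component of $P-\beta_\tau$. A bag is \emph{rigid} if its torso is $3$-connected.

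\section{Problem Definition and Overview of the Algorithm}
\label{overview}

We consider the following problem, in which we may assume $k\ge1$.

\begin{center}
\fbox{\parbox{11cm}{
$k$-\textsc{Apex} problem:\\[2pt]
\begin{tabular}{p{1cm}p{9.5cm}}
Input: & An $n$-vertex graph $G$ and an integer $k$.\\
Task: & Return an apex set of size at most $k$, or report that none exists.
\end{tabular}}}
\end{center}

\begin{theorem}
\label{main}
There is a deterministic algorithm $\mathcal A$ that solves $k$-\textsc{Apex} in time $2^{O(k)}n$.
\end{theorem}

In a \emph{restricted instance} we are also given a set $U$ of vertices that the solution must avoid. The two phases of $\mathcal A$ achieve the following.

\begin{theorem}[Phase I]
\label{thmI}
Suppose that together with $G$ and $k$ we are given
\textup{(A)} a matching $\mu$ such that $G/\mu$ is planar, or
\textup{(B)} an apex set of size at most $3k$.
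In time $2^{O(k)}n$ we can construct $2^{O(k)}$ restricted instances, each with at most $2n$ vertices, treewidth $O(k)$ and parameter at most $k$. If $G$ has a solution, then so does one of these instances, and a solution of any of them yields a solution for $G$.
\end{theorem}

\begin{theorem}[Phase II]
\label{thmII}
A restricted instance of treewidth at most $w$ can be solved in time $2^{O(k+w)}n$.
\end{theorem}

We need some known results. The first is the decomposition into blocks and $3$-connected components, with cycles further divided into triangles.

\begin{theorem}[\cite{tut66,hop73}]
\label{tutte}
In linear time one can compute a tree decomposition of a given graph in which every bag is rigid or has at most three vertices, and every adhesion set has at most two vertices. If an adhesion set has two vertices, then both sides of the corresponding separation contain a path joining them.
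\end{theorem}

Two bridges of a cycle \emph{overlap} if they have three common attachments, or if the cycle has four distinct vertices that are alternately attachments of the one and of the other.

\begin{theorem}[\cite{aus61}, see also \cite{moh01}]
\label{overlap}
Let $C$ be a cycle of a graph $F$ such that $C\cup Q$ is planar for every $C$-bridge $Q$. A family of $C$-bridges can be drawn on one side of $C$ if and only if no two of them overlap. Thus $F$ is planar if and only if the overlap relation is bipartite.
\end{theorem}

\begin{theorem}[\cite{kor21}]
\label{twapprox}
Given a graph of treewidth at most $w$, a tree decomposition of width at most $2w+1$ can be found in time $2^{O(w)}n$.
\end{theorem}

\begin{theorem}[\cite{sch19}]
\label{canon}
For an object of size $s$ built from an $m$-element ground set by repeatedly forming sets and tuples, a canonical form under renaming of the ground set can be computed in time $2^{O(m)}s^{O(1)}$.
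\end{theorem}

We also use that a $3$-connected planar graph has a unique embedding in the sphere up to reflection. Its faces are bounded by cycles, and two faces share at most a vertex or an edge \cite{moh01}. Finally, there are $2^{O(m)}$ rooted planar maps with at most $m$ edges \cite{tut63}.

\begin{figure}[t]
\begin{center}
\fbox{\parbox{11cm}{
\textbf{Algorithm $\mathcal A(G,k)$:}
\begin{enumerate}
\item If $G$ has no edges, return $\emptyset$. If it has more than $(k+3)n$ edges, reject.
\item Find a maximal matching $\mu$. From each class of unmatched vertices with the same neighbourhood, delete all but $k+3$. If more than $c_k|\mu|$ vertices remain, reject.
\item Run $\mathcal A(G/\mu,k)$. Let $S_1$ be the preimage of its solution in $G$.
\item Find an apex set $S_2$ of $G-S_1$ of size at most $k$, using Phase I(A) and Phase II.
\item Solve the problem on $G$, using Phase I(B) with $S_1\cup S_2$ and Phase II.
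\end{enumerate}
If one of Steps 3--5 finds no solution, reject.}}
\end{center}
\caption{Algorithm $\mathcal A$.}
\label{figA}
\end{figure}

\begin{proof}[of Theorem~\ref{main}, assuming Theorems~\ref{thmI} and~\ref{thmII}]
The algorithm is shown in Fig.~\ref{figA}. Step 1 is correct by Euler's formula. In Step 2, a solution of the reduced graph spares three vertices of each trimmed class. It therefore spares at most two of their neighbours, so the deleted vertices of the class can be put back without losing planarity.

Suppose that the reduced graph has a solution $X$, and let $s=2|\mu|$. By (E), the number of its vertices is at most
\[
s+k+2s+(k+3)2^k(1+s+3s).
\]
So the rejection in Step 2 is correct for a suitable $c_k=2^{O(k)}$. Steps 3 and 4 work on minors of $G$, so they succeed if $G$ has a solution. In that case $S_1\cup S_2$ is an apex set of size at most $3k$, as Step 5 requires.

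The classes in Step 2 can be found by radix sort. Hence a call takes time $2^{O(k)}n$ apart from the recursion, which is on at most $(1-1/c_k)n$ vertices. The total time is $c_k2^{O(k)}n=2^{O(k)}n$.
\qed
\end{proof}

\section{Phase I of Algorithm $\mathcal A$}
\label{phaseI}

In both parts of Theorem~\ref{thmI} we try several periodic sets of levels, one of which is avoided by a solution.

\medskip
\textbf{Reduction A: Undoing a contraction.}
We start with a gluing lemma. Related planarity criteria are used in \cite{jan14,jan22}.

\begin{lemma}
\label{glue}
Let $V(F)$ be partitioned into nonempty connected sets $I$, $\Sigma$, $I'$, with no edge between $I$ and $I'$. If $F/I$ and $F/I'$ are planar, then $F$ is planar.
\end{lemma}

\begin{proof}
We use induction on $|\Sigma|$. If $|\Sigma|=1$, or if $I$ has no neighbour, then $F$ is a union of two planar graphs sharing at most one vertex. Otherwise $J=(F/I)-I'$ is connected and has at least three vertices.

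Suppose that $J$ has a cut vertex $v$. Then $v\in\Sigma$, and some component $D$ of $J-v$ is contained in $\Sigma$. The set $\Sigma\setminus D$ is connected, and $D$ has no neighbour in $I$. If $D$ has a neighbour in $I'$, move $D$ into $I'$ and apply induction. If not, then $v$ is the only neighbour of $D$ and $F[D\cup\{v\}]$ is planar, so we apply induction to $F-D$.

Now let $J$ be $2$-connected, and let $N$ be the set of neighbours of $I'$. As $F/I/I'$ is planar, $N$ lies on a cycle $C$ of $J$. In every embedding of $F/I/I'$, the order of $N$ around the contracted vertex $I'$ is its order on $C$. Contracting $I$ does not change the order around $I'$, so the same holds in $F/I'$. Hence $F-I'$ can be drawn in a disc with $N$ on the boundary in this order. In an embedding of $F/I$, the set $I'$ lies on one side of $C$. So $F[I']$ with its edges to $N$ has such a drawing too. Glue the two discs.
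\qed
\end{proof}

\begin{proof}[of Theorem~\ref{thmI}(A)]
Give each vertex of $G$ the level of its image in $G/\mu$. Then (L2) holds in $G$ with a connected set in place of the cycle. Let $p=3(k+1)$, fix $j\in\{0,\dots,k\}$, and consider the integers $a\equiv 3j\pmod p$. The \emph{band} of $a$ is the graph induced by the levels $a,\dots,a+p+2$. Let $U_j$ be the union of the levels $a,a+1,a+2$ over all these $a$.

The $j$-th instance is the disjoint union of the bands, with all copies of vertices of $U_j$ undeletable. Its treewidth is $O(k)$ by (L3). The sets $U_0,\dots,U_k$ are disjoint, and a vertex outside $U_j$ lies in only one band. So a solution for $G$ solves one of the instances.

Conversely, let $X$ solve the $j$-th instance. We show by induction on $a$ that the subgraph $F$ of $G-X$ induced by the levels up to $a+p+2$ is planar. For $a\le1$ it lies within one band. For $a>1$ we know that the levels up to $a+2$ induce a planar subgraph of $F$, and so do the levels from $a$ on.

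Consider the components of the subgraph of $F$ induced by the levels from $a+2$ on. Those without a neighbour on level $a+1$ are planar components of $F$, and we discard them. Let $I_1,\dots,I_r$ be the others. Since $X$ avoids level $a+2$, each $I_i$ meets this level in a connected set, by (L2). So contracting all the sets $I_i$ gives a planar graph.

We undo these contractions one by one. Let $F'$ be the graph just after $I=I_i$ has been restored, so that $F'/I$ is planar. Let $Q$ be the component containing $I$ in the part of $F'$ from level $a+1$ on. By (L2) its vertices of level $a+1$ form a connected set, so $\Sigma=V(Q)\setminus I$ is connected. The neighbours of $Q$ lie in a connected set of level $a$. Let $I'$ be the component of $F'-Q$ containing that set. Then $I\cup\Sigma\cup I'$ is separated from the rest of $F'$, and contracting $I'$ in it gives a minor of the band of $a$ with $X$ deleted. By Lemma~\ref{glue}, $F'$ is planar.
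\qed
\end{proof}

\textbf{Reduction B: Using an approximate solution.}
Let $S$ be an apex set with $|S|\le 3k$. We try all possible intersections of the solution with $S$, delete the chosen vertices, and lower the budget accordingly. We then look for a solution disjoint from the rest of $S$, which we again call $S$. In the estimates below, $k$ keeps its original value.

Let $H=G-S$, and delete the components of $H$ that have no neighbour in $S$. Apply Theorem~\ref{tutte} to each other component, and take a minimal subtree whose bags cover the neighbours of $S$ in it. Each component $D$ of what lies outside these bags has one or two neighbours in $G$. If it has two, then $D$ together with these neighbours and an edge between them is planar, by the last part of Theorem~\ref{tutte}. Contract each such $D$ into a neighbour. The result is a minor of $G$ whose apex sets are apex sets of $G$, so we replace $G$ by it. The chosen subtrees are tree decompositions of the components of the new graph $H$, with the same rigid torsos.

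Embed every rigid torso and compute its levels. A vertex of a rigid bag is \emph{critical} if it lies in another bag or has a neighbour in $S$. A non-critical vertex has the same incident edges in $G$ as in the torso.

For a cycle $C$ of a $3$-connected plane graph $K$, let $K_C$ be the union of the boundaries of the faces incident with a vertex of $C$.

\begin{lemma}
\label{sides}
Let $a,b\in V(K_C)$ lie strictly on different sides of $C$ in $K$. In any planar graph containing $K_C$, every path from $a$ to $b$ meets $C$.
\end{lemma}

\begin{proof}
Consider any embedding of $K_C$. For $v\in V(C)$, the boundaries of the faces of $K$ at $v$ form a subdivided wheel. So the rotation at $v$ is either the same as in $K$ or reversed. The two faces at an edge $uv$ of $C$ give three internally disjoint paths from $u$ to $v$. Hence the rotation is reversed at $u$ if and only if it is reversed at $v$. Up to reflection, every edge therefore leaves $C$ on the same side as in $K$. As $K_C$ is connected, $C$ separates $a$ from $b$.
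\qed
\end{proof}

\begin{lemma}
\label{critical}
If $G$ has an apex set $X$ of size at most $k$ disjoint from $S$, then in each rigid torso $K$ at most $60k$ levels contain critical vertices.
\end{lemma}

\begin{proof}
Contract each component of $H-V(K)$ that has a neighbour in $K$ into one such neighbour. This produces $K$. Call a vertex of $K$ \emph{exposed} if it is now adjacent to $S$. By the minimality of the subtree, there is a neighbour of $S$ outside $K$ beyond each adhesion set of this bag. Hence every critical vertex is exposed or adjacent in $K$ to an exposed vertex. It suffices to show that at most $20k$ levels contain exposed vertices.

Let $\bar X$ be the image of $X$ in $K$. At most $5k$ levels are within distance two of a level meeting $\bar X$. From the other levels with exposed vertices, choose at least a third so that any two chosen levels differ by at least three. Take an exposed vertex $a_i$ on each chosen level, and an edge $a_is_i$ with $s_i\in S$. The graph $J$ consisting of $K-\bar X$, the vertices of $S$ and these edges is a minor of $G-X$, so it is planar.

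We claim that $a_is_i$ lies on no cycle of $J$. Let $C$ bound the face of $K-a_i$ containing $a_i$. By (L1), $K_C$ avoids $\bar X$ and all other vertices $a_j$. Follow a supposed cycle from $a_i$ through $s_i$ until it first returns to $K_C$, at a vertex $b$. Apart from $a_is_i$, all edges of $J$ at $V(C)\cup\{a_i\}$ belong to $K_C$. So $b$ lies strictly on the other side of $C$ from $a_i$, contrary to Lemma~\ref{sides}.

Thus the chosen edges form a forest on $S$ and the components of $K-\bar X$. By $3$-connectivity and (E), there are at most $2k$ such components. So at most $5k$ levels were chosen, and at most $5k+3\cdot5k$ levels contain exposed vertices.
\qed
\end{proof}

We abandon the current choice of deleted vertices if the bound of Lemma~\ref{critical} fails. Otherwise let $p=7(61k+1)$. In a rigid torso, the \emph{zone} of a residue $j\in\{0,7,\dots,p-7\}$ consists of the levels congruent to one of $j-3,\dots,j+3$ modulo $p$. These zones are disjoint. So in each rigid torso we can choose residues $j_0,\dots,j_k$ whose zones contain no critical vertex.

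Let $U_i$ be the union, over all rigid torsos, of the zones of their residues $j_i$. The sets $U_0,\dots,U_k$ are disjoint. Obtain $G_i$ from $G$ by contracting, in each rigid torso, every component of every level congruent to $j_i$. The $i$-th instance is $G_i$, with $S$ and the image of $U_i$ undeletable.

\begin{lemma}
\label{safe}
A set $X$ disjoint from $U_i$ is an apex set of $G$ if and only if it is an apex set of $G_i$.
\end{lemma}

\begin{proof}
The graph $G_i-X$ is a minor of $G-X$. For the converse, we undo the contractions in $G_i-X$ one by one. Let $R$ be the set just restored, lying on level $j$ of the torso $K$. Let $F$ be the current graph, so that $F/R$ is planar. Let $A$ be the component containing $R$ in the subgraph of $F$ induced by the levels $j-3,\dots,j+3$ of $K$. It is a minor of $K$, so it is planar.

Suppose that $F$ is not planar, and take a minimal nonplanar graph $F^*$ with $A\subseteq F^*\subseteq F$. As $A$ and $F-A$ are planar, some edge $e$ of $F^*$ outside $A$ has an end $a$ in $A$. The zone has no critical vertex, so $a$ has level $j+3$ or $j-3$. In the first case use (L2) to choose a cycle $C$ of level $j+2$ enclosing $a$. In the second case choose a cycle $C$ of level $j-2$ enclosing $R$. In both cases $C$ separates $a$ from $R$ in $K$. It follows that $C\subseteq A$. By (L1), also $K_C\subseteq A$, and $K_C$ avoids level $j$.

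In $A-C$ there are paths from $a$ and from $R$ to neighbours of $C$ on their respective sides. By Lemma~\ref{sides}, applied to $F^*/R$, the vertex $a$ and the set $R$ lie in different components of $F^*-C$. So the $C$-bridge of $F^*$ containing $R$ does not contain $e$. Its union with $C$ is therefore planar, by the minimality of $F^*$. All other $C$-bridges, and all attachment sets, are the same as in the planar graph $F^*/R$. By Theorem~\ref{overlap}, $F^*$ is planar, a contradiction.
\qed
\end{proof}

\begin{proof}[of Theorem~\ref{thmI}(B)]
A solution avoids some $U_i$, so the reduction is correct by Lemma~\ref{safe}. By (L2), each block of a contracted torso is, apart from at most one vertex, a minor of the graph induced by $p$ consecutive levels. So the contracted torsos have treewidth $O(k)$. Their adhesion sets are cliques untouched by the contractions. Hence $G_i-S$ has treewidth $O(k)$, and so does $G_i$. There are at most $8^k(k+1)$ instances, each constructed in time $k^{O(1)}n$.
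\qed
\end{proof}

\section{Phase II of Algorithm $\mathcal A$}
\label{phaseII}

We describe a partial solution by cutting it into bridges and recording what can be drawn around each of them.

\medskip
\textbf{Windows and types.}
Two graphs containing a set $T$ of \emph{terminals} are \emph{equivalent over $T$} if, for every graph $\Gamma$ meeting them only in $T$, their unions with $\Gamma$ are both planar or both nonplanar. A \emph{piece} is a bridge with at least two attachments, which we regard as its terminals. If it is a single edge, we think of it as subdivided.

A \emph{window} is a cyclic order of two or more terminals, and a \emph{pattern} is a set of windows. No terminal is a cut vertex of its piece. So in an embedded piece, the boundary walk of a face visits each terminal at most once. Each face with at least two terminals thus defines a window. These windows form the \emph{pattern of the embedding}.

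The \emph{wheel} $\Wh(W)$ of a window $W$ consists of a cycle through $W$ in the given order and a new hub adjacent to all vertices of $W$. For a pattern $\pi$, let $\Wh(\pi)$ be the union of the wheels of its windows. The \emph{type} of a graph $Q$ with terminals is
\[
\type(Q)=\{\pi \mid Q\cup \Wh(\pi)\text{ is planar}\}.
\]
In an embedding of $Q\cup\Wh(W)$, the spokes can be thickened to a closed disc that meets $Q$ exactly in the vertices of $W$, and these lie on its boundary in the order $W$. In particular, $Q\cup\Wh(W)$ is planar if and only if $Q$ can be drawn in a disc with $W$ on the boundary.

A graph $\Gamma$ \emph{fits} $\pi$ if it is planar and its $T$-bridges with at least two attachments can be assigned to windows of $\pi$ so that the following holds. The bridges assigned to $W$ have their attachments in $W$, and their union with $\Wh(W)$ is planar.

\begin{lemma}
\label{fit}
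Let $Q$ and $\Gamma$ meet exactly in the terminal set $T$ of $Q$.
\begin{enumerate}
\item[(i)] If $Q$ is a piece that has pattern $\pi$ in an embedding of $Q\cup\Gamma$, then $\pi\in\type(Q)$ and $\Gamma$ fits $\pi$.
\item[(ii)] If $\pi\in\type(Q)$ and $\Gamma$ fits $\pi$, then $Q\cup\Gamma$ is planar.
\end{enumerate}
Consequently, two pieces are equivalent if and only if they have the same type.
\end{lemma}

\begin{proof}
For (i), draw each wheel in a face defining its window, and assign each bridge of $\Gamma$ to the window of the face containing it. Two faces can define the same window only if it has two terminals, since otherwise we would obtain a planar $K_{3,3}$. In that case their contents can be drawn side by side. For (ii), thicken the spokes of the wheels to discs that meet only in terminals, and draw the assigned bridges in them. Planar bridges with at most one attachment can always be added.
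\qed
\end{proof}

A cyclic order $\sigma$ of the whole of $T$ is \emph{compatible} with $\pi$ if $\Wh(\sigma)\cup\Wh(\pi)$ is planar.

\begin{lemma}
\label{orders}
Let $Q$ be a piece, and let $Y\subseteq Q$ be a tree whose leaves are the terminals. In any embedding of $Q\cup\Wh(\pi)$, the order of the terminals around $Y$ is compatible with $\pi$. Any one order is compatible with only $2^{O(|T|)}$ patterns.
\end{lemma}

\begin{proof}
For the first claim, contract $Y-T$ to a hub and draw a rim alongside its spokes. For the second, draw $\Wh(\pi)$ in a disc with $T$ on the boundary in the given order. Its spokes and the boundary circle form a planar map, which has $O(|T|)$ edges by (E). Rooted at a fixed boundary edge, this map determines $\pi$.
\qed
\end{proof}

The next lemma lets us compute with types alone. Let $F=\Gamma\cup Q_1\cup\dots\cup Q_d$, where each $Q_i$ is a piece that meets the other graphs only in its terminal set $T_i$. Let $\pi_i$ be a pattern on $T_i$, and let $\sigma_i$ be an order compatible with it. We call $(\pi_1,\dots,\pi_d)$ \emph{feasible} if
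\begin{enumerate}
\item[(a)] $\Gamma\cup\Wh(\sigma_1)\cup\dots\cup\Wh(\sigma_d)$ is planar, and
\item[(b)] for each $i$, every $T_i$-bridge of $F$ other than $Q_i$ has at most one attachment, or has all its attachments in one window of $\pi_i$.
\end{enumerate}

\begin{lemma}
\label{feasible}
Feasibility depends neither on the interiors of the pieces nor on the choice of the orders $\sigma_i$. The patterns of the pieces in any embedding of $F$ are feasible. If $(\pi_1,\dots,\pi_d)$ is feasible and $\pi_i\in\type(Q_i)$ for all $i$, then $F$ is planar.
\end{lemma}

\begin{proof}
Condition (b) for $i$ is unchanged if another piece $Q_j$ is replaced by any piece or wheel on $T_j$. Let $\Gamma'$ be a graph whose $T_i$-bridges are as in (b). We claim that
\begin{equation}
\label{swap}
\Gamma'\text{ fits }\pi_i \iff \Gamma'\cup\Wh(\sigma_i)\text{ is planar}.
\end{equation}
The forward direction is Lemma~\ref{fit}(ii). For the converse, draw $\Gamma'$ in a disc with boundary order $\sigma_i$. By compatibility, each window of $\pi_i$ is a restriction of $\sigma_i$. So we may assign each bridge to any window containing its attachments.

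By (\ref{swap}), we can change the orders in (a) one at a time. By (\ref{swap}) and Lemma~\ref{fit}(ii), we can also replace the wheels one at a time by pieces $Q_i$ with $\pi_i\in\type(Q_i)$. Finally, the patterns of an embedding of $F$ satisfy (b). Turning all the pieces of this embedding into wheels, as in Lemma~\ref{orders}, gives (a).
\qed
\end{proof}

A compatible order can be read from an embedding of $\Wh(\pi_i)$ together with a star on $T_i$. So feasibility can be tested in polynomial time.

\medskip
\textbf{Records.}
Let $G$ be a graph and $B\subseteq V(G)$. A \emph{configuration} of $(G,B)$ is a pair $(X,M)$, where $X$ is an apex set and $B\setminus X\subseteq M\subseteq V(G)\setminus X$. We \emph{list} all $M$-bridges of $G-X$ with at least three attachments, and one bridge for each attachment set of size two. The \emph{record} of $(X,M)$ consists of $M$ and the attachment sets and types of the listed bridges, with multiplicity. Records that differ only by a renaming of $M\setminus B$ are regarded as equal. By (E), the listed bridges have at most $12|M|$ attachments in total.

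If two bridges of a planar graph have the same two attachments, then each of them is equivalent to an edge. So removing the unlisted bridges gives an equivalent graph. With Lemma~\ref{fit}, this has two consequences.
\begin{description}
\item[(R1)] The record determines $X\cap B$, and it determines $G-X$ up to equivalence over $B\setminus X$.
\item[(R2)] If $M\subseteq M'$, then the record of $(X,M')$, with the subset $M$ marked, determines the record of $(X,M)$.
\end{description}
For (R2), note that the attachment sets show which $M'$-bridges make up each $M$-bridge.

The following theorem is the core of the paper. We prove it in Sect.~\ref{counting}.

\begin{theorem}
\label{count}
For every graph $G$, every $B\subseteq V(G)$ and every $m\ge 1$, the configurations with $|X|+|M|\le m$ have only $2^{O(m)}$ different records. The implied constant is absolute.
\end{theorem}

\textbf{Algorithm for Phase II.}
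The algorithm keeps in $M$ some vertices that have already left the current bag. This prevents the types from becoming large.

\begin{proof}[of Theorem~\ref{thmII}]
By Theorem~\ref{twapprox} we obtain a nice tree decomposition of width $O(w)$ with $w^{O(1)}n$ nodes \cite{cyg15}. Its leaves and root have empty bags, and each non-leaf node introduces a vertex, introduces an edge, forgets a vertex, or joins two children. Consider a node with bag $B$, and let $G'$ be the graph introduced in its subtree.

An entry in the table of this node consists of a set $X$, with $|X|\le k$ and $X\cap U=\emptyset$, and the record of a configuration $(X,M)$ of $(G',B)$. We maintain two invariants.
\begin{description}
\item[(I1)] Every listed bridge contains a tree of maximum degree at most $24$ whose leaves are its attachments.
\item[(I2)] Every vertex of $M\setminus B$ lies in more than $24$ listed bridges.
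\end{description}
By (I2) we have $24|M\setminus B|\le12|M|$, so $|M|\le2|B|$. A tree as in (I1) with $s$ leaves has $2^{O(s)}$ rotation systems. So by Lemma~\ref{orders}, the type of a listed bridge with $s$ attachments has $2^{O(s)}$ members. We store the types explicitly.

At a leaf there is just the empty entry. An introduced vertex is put into $M$ or, if it is not in $U$, into $X$; we try both options. An introduced edge with both ends in $M$ becomes a new bridge. Forgetting a vertex changes only $B$. At a join node we take the union of every two entries that agree on $X\cap B$. We discard a result if it has $|X|>k$ or is not planar. Planarity is tested by Lemma~\ref{feasible}, trying all $2^{O(w)}$ ways of choosing one pattern from each type. Repeated attachment sets of size two are then dropped. These operations preserve (I1).

To restore (I2), suppose that $v\in M\setminus B$ lies in at most $24$ listed bridges. Remove $v$ from $M$. The bridges at $v$ merge into one bridge $Q$, which we drop if it has fewer than two attachments or repeats a listed pair. Otherwise take the union of their trees, keep one edge at each attachment of $Q$, and prune all other leaves. This shows (I1) for $Q$.

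We can test whether $\pi\in\type(Q)$ in time $2^{O(w)}$, by Lemma~\ref{feasible} with $\Gamma=\Wh(\pi)$. A type is closed under removing a terminal from a window, where a window left with one terminal disappears. So $\type(Q)$ can be generated from the empty pattern with $w^{O(1)}$ tests per member. After $O(w)$ such steps, (I2) holds.

Finally, we recognize equal records by Theorem~\ref{canon}, keeping $B$ fixed by including it as a tuple. For each record we keep one entry with $|X|$ minimum. By Theorem~\ref{count} the table has $2^{O(k+w)}$ entries, so each node takes time $2^{O(k+w)}$.

For correctness, let $X$ be an apex set of $G'$ of size at most $k$ that avoids $U$. We claim that the table contains a set $X'$ with $|X'|\le|X|$ and $X'\cap B=X\cap B$, such that $G'-X'$ and $G'-X$ are equivalent over $B\setminus X$. This follows by induction over the decomposition. The four operations preserve equivalence, and by (R1) so does the choice among entries with equal records. Hence the table of the root contains a solution if one exists.
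\qed
\end{proof}

\section{The Number of Records}
\label{counting}

We first prove Theorem~\ref{count} for planar graphs, and then reduce the general case to this one. Nothing in this section has to be computed. Both parts use the following marking lemma.

\begin{lemma}
\label{marking}
Take a decomposition of a graph $P$ as in Theorem~\ref{tutte}, and a set $\Lambda_0$ of its nodes. There are a set of nodes $\Lambda\supseteq\Lambda_0$ and a subset $A$ of $\Omega=\bigcup_{\tau\in\Lambda}\beta_\tau$ such that $|\Lambda|+\sum_{\tau\in\Lambda}|A\cap\beta_\tau|=O(|\Lambda_0|)$ and the following hold.
\begin{enumerate}
\item[(i)] Every component of $P-\Omega$ has at most four neighbours.
\item[(ii)] Every $v\in\Omega\setminus A$ lies in $\beta_\tau$ for only one $\tau\in\Lambda$. This bag is rigid, and each component of $P-\beta_\tau$ adjacent to $v$ is a component of $P-\Omega$.
\end{enumerate}
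\end{lemma}

\begin{proof}
Let $\mathcal T$ be the subtree spanned by $\Lambda_0$. Obtain $\Lambda$ by adding the nodes of degree at least three in $\mathcal T$. Let $A$ be the union of the non-rigid bags of $\Lambda$ and the adhesion sets of the edges of $\mathcal T$ incident with $\Lambda$.

A vertex in the bags of two nodes of $\Lambda$ lies in such an adhesion set at each of them. This gives the size bound and the first two assertions of (ii). Each component of the decomposition tree minus $\Lambda$ is joined to $\Lambda$ by at most two edges, which gives (i). A component of $P-\beta_\tau$ occurs only in the bags of one branch at $\tau$, and its neighbours lie in the adhesion set of that branch. If one of them is outside $A$, then the branch has no node of $\Lambda$. This completes (ii).
\qed
\end{proof}

A component of $P-\beta_\tau$ with a neighbour in $\beta_\tau\setminus A$ \emph{hangs on} $\tau\in\Lambda$. By (ii) this node is unique, and the neighbours of the component form a vertex or an edge of $K_\tau$. We use the lemma in the following form.

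\begin{description}
\item[(M)] If $A\subseteq A'\subseteq\Omega$, then each component of $P-A'$ either is a component of $P-\Omega$, or consists of some vertices of one rigid bag $\beta_\tau$ and the components hanging on $\tau$ that are adjacent to them. In the second case its neighbours lie in $\beta_\tau$.
\end{description}

\textbf{Planar graphs.}
By adding a few terminals we can make the pattern of every large bridge independent of the embedding.

\begin{lemma}
\label{rigid}
For every planar graph $Q$ and $T\subseteq V(Q)$ there is a set $T'\supseteq T$ of size $O(|T|)$ such that each $T'$-bridge with at least five attachments has the same pattern in all embeddings of $Q$.
\end{lemma}

\begin{proof}
For each vertex of $T$ choose a bag containing it. Apply Lemma~\ref{marking} to these nodes, and put $T'=A\cup T$. The interior of a $T'$-bridge $R$ with at least five attachments is of the second kind in (M), say at the node $\tau$. Fix a subdivision $S\subseteq Q$ of $K_\tau$ that has branch vertices $\beta_\tau$ and contains $Q[\beta_\tau]$. Then $R_0=R\cap S$ is a piece with the same terminals as $R$. As $S$ has a unique embedding, the pattern of $R_0$ is the same in all embeddings of $Q$.

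The rest of $R$ consists of $S$-bridges that come from the hanging components. Each of them is attached only to one non-terminal vertex of $R_0$, or only to one subdivided edge of $S$. Such an edge lies in $R_0$ and contains at most one terminal. In any embedding of $Q$, the bridge lies in a face of $S$ whose boundary cycle contains this edge as an arc. So it can be pushed into an arbitrarily thin neighbourhood of the arc, or of the vertex. Adding these bridges to $R_0$ therefore preserves the window of every face, and creates only faces with at most one terminal. Hence $R$ and $R_0$ have the same pattern.
\qed
\end{proof}

\begin{lemma}
\label{planarcount}
Theorem~\ref{count} holds for planar graphs $G$.
\end{lemma}

\begin{proof}
Add a vertex $\rho$ adjacent to one vertex of each component, and put $\rho$ into every set $X$. Fix an embedding of $G$ and a spanning tree $Y$. Order the vertices by their first visit in a fixed walk around $Y$ starting at $\rho$. These choices are common to all configurations. We give each configuration a code of $O(m)$ bits that determines its record.

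Given $(X,M)$, apply Lemma~\ref{rigid} to each $M$-bridge of $G-X$ with at least five attachments, and add the new terminals to $M$. By (E), the resulting set $M'$ has size $O(m)$. Let $N=X\cup M'$, and let $Y'$ be the subtree of $Y$ spanned by $N$. For each listed $M'$-bridge $R$ choose a tree $Y_R$ as follows. Extend the part of $Y'$ in the interior of $R$ to a spanning tree of this interior, and add one edge to each attachment. If $R$ is an edge, let $Y_R=R$.

The plane graph $F=Y'\cup\bigcup_R Y_R$ is connected, and $F-N$ is a forest. All leaves of $Y'$ lie in $N$, so at most $2|N|$ edges of $Y'$ are incident with $N$. The trees $Y_R$ contribute at most $12|M'|$ such edges. Repeatedly delete leaves of $F$ outside $N$. Then suppress the vertices of degree two that are neither in $N$ nor adjacent to it. At such a vertex, both edges or neither belong to $Y'$. We obtain a planar map with $O(m)$ edges.

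Root this map at the first edge of $Y'$ used by the walk. Mark the sets $X$, $M$, $M'$ and $B$, the edges of $Y'$, and the edges of the trees $Y_R$ incident with $N$. There are $2^{O(m)}$ marked maps. Walking around $Y'$ recovers the order of $N$. Since the order of $B$ is fixed, the map identifies every vertex of $B$. It also shows the attachments of each listed bridge $R$, and their cyclic order $\sigma_R$ around $Y_R$.

The code consists of the marked map and one item for each listed $M'$-bridge $R$. If $R$ has at most four attachments, the item is its type, for which there are $O(1)$ possibilities. If $R$ has $s\ge5$ attachments, the item is its pattern in the fixed embedding. This pattern is compatible with $\sigma_R$, so by Lemma~\ref{orders} there are $2^{O(s)}$ possibilities. Hence there are $2^{O(m)}$ codes.

Suppose that two configurations have the same code, and identify their sets $M'$ accordingly. Their listed $M$-bridges then correspond to each other. Those with at most four attachments are $M'$-bridges, so their types agree. Let $Q$ and $\hat Q$ be corresponding $M$-bridges with at least five attachments, and suppose that $Q\cup\Gamma$ is planar. By Lemma~\ref{rigid}, in an embedding of this graph the $M'$-bridges in $Q$ with at least five attachments have the patterns given in the code. These patterns also belong to the types of their counterparts in $\hat Q$. By Lemma~\ref{feasible}, we can replace all these bridges by their counterparts and keep planarity. The other listed bridges are equivalent to their counterparts, and unlisted bridges do not matter. So $\hat Q\cup\Gamma$ is planar. By symmetry $Q$ and $\hat Q$ have the same type, and the records are equal.
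\qed
\end{proof}

\textbf{Four disjoint apex sets.}
We now show that a graph with four disjoint apex sets is not far from the planar case.

\begin{lemma}
\label{patch}
Suppose that $Z\subseteq V(G)$ contains four pairwise disjoint apex sets of $G$. Then there is a set $Z'\supseteq Z$ of size $O(|Z|)$ such that the $Z'$-bridges can be partitioned into groups whose unions $G_1,\dots,G_r$ are planar and satisfy $\sum_i|V(G_i)\cap Z'|=O(|Z|)$.
\end{lemma}

\begin{proof}
Let $X_1,\dots,X_4$ be the apex sets, and let $P=G-Z$. The \emph{colours} of a subset of $V(P)$ are its neighbours in $Z$. Any two vertices of $Z$ avoid some $X_i$, so together with $V(P)$ they induce a planar graph.

\emph{Step 1: A counting inequality.}
Let $\mathcal H$ be a family of disjoint connected sets that includes every vertex of $Z$ as a singleton. Consider further connected sets $C$, disjoint from these and from each other. Suppose that each $C$ is adjacent to $d(C)\ge3$ members of $\mathcal H$, of which $d_i(C)$ lie outside $X_i$. Euler's formula in a bipartite minor of $G-X_i$ gives $\sum_C(d_i(C)-2)\le2|\mathcal H|$. Also $\sum_i(d_i(C)-2)\ge3d(C)-8\ge d(C)/3$. Hence
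\begin{equation}
\label{sparse}
\sum_C d(C)\le24|\mathcal H|.
\end{equation}

\emph{Step 2: Marking.}
By (\ref{sparse}), $P$ has at most $8|Z|$ disjoint connected sets with three or more colours. Decompose $P$ by Theorem~\ref{tutte}. The bags meeting a connected set form a subtree. A family of subtrees of a tree without $q+1$ disjoint members can be hit by $q$ nodes. So there is a set $\Lambda_0$ of at most $8|Z|$ nodes whose bags meet all connected sets with three or more colours. Apply Lemma~\ref{marking}. Every component of $P-\Omega$ now has at most two colours. Call a hanging component \emph{rich} if it has exactly two.

\emph{Step 3: There are $O(|Z|)$ rich components.}
Let $\tau\in\Lambda$ have a rigid bag. Doubling the edges of $K_\tau$ gives a $6$-edge-connected multigraph. It has three edge-disjoint spanning trees, by the theorem of Nash-Williams and Tutte \cite{die17}. So $K_\tau$ has three spanning trees with no common edge. For one of them, $Y_\tau$, at least a third of the rich components hanging on $\tau$ have a neighbourhood in $P$ that is not an edge of $Y_\tau$. Call these components \emph{spare}, and let $P'$ be $P$ minus all spare components.

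Each edge of $Y_\tau$ with an end outside $A$ is an edge of $P$, or is realized by a path through a hanging component that is not spare. At most $|A\cap\beta_\tau|$ edges of $Y_\tau$ have both ends in $A$. So $\beta_\tau$ meets at most $|A\cap\beta_\tau|+1$ components of $P'$. Let $\mathcal H$ consist of these components, over all $\tau$, and the singletons of $Z$. Then $|\mathcal H|=O(|Z|)$, and every spare component is adjacent to at least three members of $\mathcal H$. The claim follows from (\ref{sparse}).

\emph{Step 4: Planar bridges.}
Let $A'$ consist of $A$ and the neighbours in $P$ of all rich components. Put $Z'=Z\cup A'$. We show that every $Z'$-bridge of $G$ is planar. This is clear if it contains at most two vertices of $Z$. By (M), any other bridge is contained in a graph $J$ of the following form. For a rigid bag $\beta_\tau$, take the subgraph of $G$ induced by $\beta_\tau$, $Z$ and the non-rich components hanging on $\tau$. Delete the edges inside $Z$, and add the missing edges of $K_\tau$. Each $K_\tau$-bridge of $J$ contains at most one vertex of $Z$.

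We first show that $K_\tau$ together with any two of these bridges is planar. Start from the planar graph induced by $V(P)$ and their at most two vertices of $Z$. Delete the edges between $Z$ and those components of $P-\beta_\tau$ that are not in $J$. Every component of $P-\beta_\tau$ now has at most one colour.

Let $uv$ be a missing edge of $K_\tau$, and let $D$ be a component of $P-\beta_\tau$ adjacent to $u$ and $v$. Then $D$ is the interior of a piece with at most three terminals. As $K_\tau-uv$ is connected, $P-D$ contains a path from $u$ to $v$. So $u$ and $v$ lie on a common face of this piece. One of the two boundary arcs between them contains no third terminal, and we draw $uv$ alongside that arc. Doing this for all missing edges proves the assertion about two bridges.

Now embed $K_\tau$. Bridges whose attachments lie within a vertex or an edge of $K_\tau$ can be added last, next to that vertex or edge. For every other bridge, exactly one face contains all its attachments. Two bridges belonging to the same face can be drawn in it together, so they do not overlap. By Theorem~\ref{overlap}, $J$ is planar.

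\emph{Step 5: Grouping.}
Let each $Z'$-bridge with at least three attachments form its own group. By (\ref{sparse}), these have $O(|Z'|)$ attachments in total. Group the other bridges by their attachment sets. Each such group contains at most two vertices of $Z$, so it is a subgraph of some $G-X_i$ and is planar. By (E), applied to the four graphs $G-X_i$, there are $O(|Z'|)$ such groups with a nonempty attachment set.
\qed
\end{proof}

\textbf{The general case.}
We find four disjoint apex sets among the very sets that we are counting, in the manner of a sunflower argument.

\begin{proof}[of Theorem~\ref{count}]
We split the configurations into classes in four rounds, starting with a single class. In round $i$, choose a member $(X_i,M_i)$ of each current class, and split the class according to the set $D_i=X\cap X_i$. At the end there are at most $2^{4m}$ classes. Fix one of them, with its sets $X_1,\dots,X_4$, and put $D=D_1\cup\dots\cup D_4$.

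Every configuration in the class has $D\subseteq X$. For $i<j$, the set $X_j$ was chosen after round $i$, so $X_i\cap X_j=D_i\subseteq D$. Thus the sets $X_i\setminus D$ are pairwise disjoint apex sets of $G-D$. Apply Lemma~\ref{patch} to $G-D$ and
\[
Z=(B\cup X_1\cup\dots\cup X_4)\setminus D,
\]
which has at most $5m$ vertices. Let $G^*$ be the disjoint union of the resulting graphs $G_i$, and let $B^*$ be the set of copies of vertices of $Z'$. Then $G^*$ is planar and $|B^*|=O(m)$.

For a configuration $(X,M)$ in the class, put $M'=M\cup(Z'\setminus X)$. The copies of the vertices of $X$ and of $M'$ form a configuration $(X^*,M^*)$ of $(G^*,B^*)$, of size $O(m)$. Since $Z'\subseteq X\cup M'$, the $M'$-bridges of $G-X$ are exactly the $M^*$-bridges of $G^*-X^*$, with copies replaced by their originals. So the record of $(X^*,M^*)$ and the sets $X\cap Z'$ and $M\cap Z'$ determine the record of $(X,M')$ with $M$ marked. By (R2), they determine the record of $(X,M)$. By Lemma~\ref{planarcount}, there are $2^{O(m)}$ possibilities for these data.
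\qed
\end{proof}

This completes the proofs of Theorems~\ref{thmII} and~\ref{main}.

\begin{remark}
The number four in Lemma~\ref{patch} cannot be lowered: $K_{3,n}$ has three disjoint apex sets of size one. We have made no attempt to optimize the constant in the exponent of Theorem~\ref{main}, and it is large. We leave open whether $k$-\textsc{Apex} can be solved in time $2^{o(k)}n^{O(1)}$, and whether Theorem~\ref{main} extends to other surfaces.
\end{remark}

\begin{thebibliography}{99}

\bibitem{aus61} L. Auslander, S.V. Parter: On imbedding graphs in the sphere. J. Math. Mech. 10 (1961)

\bibitem{bak94} B.S. Baker: Approximation algorithms for NP-complete problems on planar graphs. J. ACM 41 (1994)

\bibitem{bod96} H.L. Bodlaender: A linear-time algorithm for finding tree-decompositions of small treewidth. SIAM J. Comput. 25 (1996)

\bibitem{cyg15} M. Cygan, F.V. Fomin, {\L}. Kowalik, D. Lokshtanov, D. Marx, M. Pilipczuk, M. Pilipczuk, S. Saurabh: Parameterized Algorithms. Springer (2015)

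\bibitem{die17} R. Diestel: Graph Theory, 5th edn. Springer (2017)

\bibitem{dor10} F. Dorn, E. Penninkx, H.L. Bodlaender, F.V. Fomin: Efficient exact algorithms on planar graphs: exploiting sphere cut decompositions. Algorithmica 58 (2010)

\bibitem{fom12} F.V. Fomin, D. Lokshtanov, N. Misra, S. Saurabh: Planar $\mathcal F$-deletion: approximation, kernelization and optimal FPT algorithms. FOCS 2012

\bibitem{hop73} J.E. Hopcroft, R.E. Tarjan: Dividing a graph into triconnected components. SIAM J. Comput. 2 (1973)

\bibitem{hop74} J.E. Hopcroft, R.E. Tarjan: Efficient planarity testing. J. ACM 21 (1974)

\bibitem{jan14} B.M.P. Jansen, D. Lokshtanov, S. Saurabh: A near-optimal planarization algorithm. SODA 2014

\bibitem{jan22} B.M.P. Jansen, M. W{\l}odarczyk: Lossy planarization: a constant-factor approximate kernelization for planar vertex deletion. STOC 2022; arXiv:2202.02174

\bibitem{kaw09} K. Kawarabayashi: Planarity allowing few error vertices in linear time. FOCS 2009

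\bibitem{kim16} E.J. Kim, A. Langer, C. Paul, F. Reidl, P. Rossmanith, I. Sau, S. Sikdar: Linear kernels and single-exponential algorithms via protrusion decompositions. ACM Trans. Algorithms 12 (2016)

\bibitem{kle08} P.N. Klein: A linear-time approximation scheme for TSP in undirected planar graphs with edge-weights. SIAM J. Comput. 37 (2008)

\bibitem{koc19} T. Kociumaka, M. Pilipczuk: Deleting vertices to graphs of bounded genus. Algorithmica 81 (2019); arXiv:1706.04065

\bibitem{kor21} T. Korhonen: A single-exponential time 2-approximation algorithm for treewidth. FOCS 2021

\bibitem{kun26} M. Kundu, F. Panolan, S. Saurabh, J. Xue, M. Zehavi: After ETH: foundations of subexponential parameterized algorithms. arXiv:2612.03668 (2026)

\bibitem{lew80} J.M. Lewis, M. Yannakakis: The node-deletion problem for hereditary properties is NP-complete. J. Comput. Syst. Sci. 20 (1980)

\bibitem{mar12} D. Marx, I. Schlotter: Obtaining a planar graph by vertex deletion. Algorithmica 62 (2012); arXiv:0812.4919

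\bibitem{moh01} B. Mohar, C. Thomassen: Graphs on Surfaces. Johns Hopkins University Press (2001)

\bibitem{mor24} L. Morelle, I. Sau, G. Stamoulis, D.M. Thilikos: Faster parameterized algorithms for modification problems to minor-closed classes. TheoretiCS 3 (2024)

\bibitem{pil17} M. Pilipczuk: A tight lower bound for Vertex Planarization on graphs of bounded treewidth. Discrete Appl. Math. 231 (2017); arXiv:1511.08283

\bibitem{sey95} N. Robertson, P.D. Seymour: Graph minors. XIII. The disjoint paths problem. J. Combin. Theory Ser. B 63 (1995)

\bibitem{sey04} N. Robertson, P.D. Seymour: Graph minors. XX. Wagner's conjecture. J. Combin. Theory Ser. B 92 (2004)

\bibitem{sch19} P. Schweitzer, D. Wiebking: A unifying method for the design of algorithms canonizing combinatorial objects. STOC 2019; arXiv:1806.07466

\bibitem{tsu26} D. Tsur: Subexponential parameterized algorithms for graph modification problems. arXiv:2612.04656 (2026)

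\bibitem{tut63} W.T. Tutte: A census of planar maps. Canad. J. Math. 15 (1963)

\bibitem{tut66} W.T. Tutte: Connectivity in Graphs. University of Toronto Press (1966)

\end{thebibliography}

\end{document}
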